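\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\n}{\mathfrak n}
\newcommand{\ia}{\mathfrak a}
\newcommand{\iv}{\mathfrak v}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Span}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Equidistribution of higher step nilflows at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An orbit segment of length $T$ in a manifold of dimension $d$ cannot be equidistributed at scales below $T^{-1/(d-1)}$. We prove that nilflows attain this bound. On every compact nilmanifold, for almost every nilflow and for every minimal nilflow with algebraic coefficients, every orbit equidistributes at the scale $T^{-1/(d-1)+\epsilon}$ with a power saving. The same holds for anisotropic scales up to the critical volume. As applications we obtain a logarithm law for every starting point, and we show that the points $(\alpha n,\dots,\alpha n^k)$, $n\le T$, visit almost all cubes of side $T^{-1/k+\epsilon}$ in $\T^k$ when $\alpha$ is an algebraic irrational. The proof rests on a volume preserving rescaling along which the frequency of close returns is monotone.
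\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quantitative theory of general nilflows begins with the work of B.~Green and T.~Tao \cite{GT12}, later refined by J.~Leng \cite{Le23}. It resolves an orbit segment of length $T$ at a scale $T^{-\delta}$, where $\delta>0$ is small and unspecified. L.~Flaminio and G.~Forni \cite{FF14} introduced a geometric method, in which one rescales a frame of the Lie algebra and controls the close returns of the segment to a tube whose cross section has the critical volume $1/T$. They did this on quasi-Abelian nilmanifolds, and M.~Kim \cite{Ki20} treated Lie algebras satisfying a transversality condition. For arbitrary step, both papers control the returns by a Borel--Cantelli argument, which applies only to almost every starting point. Flaminio and Forni conjecture that there are no exceptional points. Kim asks for bounds valid at all points and on all nilmanifolds, including the free ones, where transversality fails in general.

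In this paper we determine the scale at which the orbits equidistribute, for all starting points and on all nilmanifolds.

Let $M=\Gamma\backslash N$ be a compact $k$-step nilmanifold of dimension $d\ge2$, with Lie algebra $\n$, Haar probability measure $\mu$ and a fixed Riemannian metric. For $X\in\n$ let $\phi^t_X(x)=x\exp(tX)$. Our Diophantine condition is that the coordinates of $X$ in a rational basis lie in a \emph{Schmidt field} $K\subset\R$ (Definition \ref{def:field}). Every real number field is a Schmidt field, and so is $\Q(\theta_1,\dots,\theta_n)$ for almost every $\theta\in\R^n$. The results below therefore apply to \emph{every minimal nilflow with algebraic coefficients} and to \emph{almost every} $X\in\n$.

\begin{theorem}\label{thm:main}
Assume that $(\phi_X^t)$ is minimal and that $X$ is defined over a Schmidt field. For every $\epsilon>0$ there exist $C,\delta>0$ such that for all $x\in M$, all $T\ge1$ and all $f\in C^1(M)$,
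\[
\left|\frac1T\int_0^Tf\circ\phi_X^t(x)\,dt-\int_Mf\,d\mu\right|
\le CT^{-\delta}\left(\|f\|_\infty+T^{-\frac1{d-1}+\epsilon}\|\nabla f\|_\infty\right).
\]
\end{theorem}

The exponent $1/(d-1)$ is optimal for every $M$, $X$ and $x$. Indeed, the $\lambda$-neighbourhood of the segment has measure $O(T\lambda^{d-1})$. With $\lambda=T^{-1/(d-1)-\epsilon}$, a cut-off function of this neighbourhood violates the inequality when $+\epsilon$ is replaced by $-\epsilon$.

Theorem \ref{thm:main} is a special case of a result for rescaled frames of the kind used in \cite{FF14,Ki20}.

\begin{theorem}\label{thm:frames}
Assume that $(\phi_X^t)$ is minimal. Let $(X,Y_1,\dots,Y_{d-1})$ be a basis of $\n$, defined over a Schmidt field, such that each $\Span(Y_i,\dots,Y_{d-1})$ is an ideal. Let
\[
\rho_1\ge\dots\ge\rho_{d-1}\ge0,\qquad \rho_1+\dots+\rho_{d-1}<1.
\]
There exist $C,\delta>0$ such that for all $x\in M$, all $T\ge1$ and all $f\in C^1(M)$,
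\[
\left|\frac1T\int_0^Tf\circ\phi_X^t(x)\,dt-\int_Mf\,d\mu\right|
\le CT^{-\delta}\Big(\|f\|_\infty+\sum_iT^{-\rho_i}\|Y_if\|_\infty\Big).
\]
\end{theorem}

The bound on $\sum\rho_i$ is again the natural one: when $\sum\rho_i>1$, the volume of the tube with transverse sides $T^{-\rho_i}$ tends to zero.

We give three applications. Let $\tau_\lambda(x,y)$ be the first time $t\ge0$ at which $\phi^t_X(x)$ is within distance $\lambda$ of $y$.

\begin{corollary}\label{cor:log}
Under the hypotheses of Theorem \ref{thm:main}, for every $x\in M$ and almost every $y\in M$,
\[
\lim_{\lambda\to0}\frac{\log\tau_\lambda(x,y)}{\log(1/\lambda)}=d-1 .
\]
\end{corollary}

\begin{corollary}\label{cor:poly}
Let $k\geq1$, and let $\alpha$ be an irrational element of a Schmidt field, for example $\alpha=\sqrt2$. For every $\epsilon>0$ there exist $C,\delta>0$ such that for all integers $T\ge1$ and all $f\in C^1(\T^k)$,
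\[
\left|\frac1T\sum_{0\le n<T}f(\alpha n,\dots,\alpha n^k)-\int_{\T^k}f\right|
\le CT^{-\delta}\left(\|f\|_\infty+T^{-\frac1k+\epsilon}\|\nabla f\|_\infty\right).
\]
In particular these $T$ points visit all but a proportion $O(T^{-\delta})$ of the cubes of a grid of mesh $\asymp T^{-1/k+\epsilon}$.
\end{corollary}

This is beyond the reach of the known bounds on Weyl sums. A bound $T^{1-\sigma}$, combined with Parseval's identity, controls a grid of at most $T^{2\sigma}$ cubes. To reach $T^{1-\epsilon}$ cubes in this way one would need square root cancellation, whereas the exponent $\sigma$ given by Vinogradov's mean value theorem \cite{BDG16} is of order $k^{-2}$.

The last application says that every orbit reproduces the spatial statistics of ergodic integrals. Let $n_l$ be the dimension of the $l$-th quotient of the descending central series. As in \cite{Ki20}, put $S=(n_1-1)(k-1)+\sum_{l\ge2}n_l(k-l)$.

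\begin{corollary}\label{cor:blocks}
Under the hypotheses of Theorem \ref{thm:main}, let $f\in C^1(M)$ be real, let $\Psi\in C^1(\R)$ be bounded with bounded derivative, and put $I_H=H^{-1/2}\int_0^Hf\circ\phi_X^t\,dt$. If $0<\eta<2/(2S+d-1)$, there is $\delta>0$ such that, uniformly in $x\in M$ and $1\le H\le T^\eta$,
\[
\frac1T\int_0^T\Psi\big(I_H(\phi^t_X(x))\big)\,dt=\int_M\Psi(I_H)\,d\mu+O(T^{-\delta}).
\]
\end{corollary}

The main step is Theorem \ref{thm:returns}. For every orbit, and for all but a proportion $T^{-\delta}$ of the times, it bounds the number of close returns by $T^\eta$ times its expected value. Thus the exceptional set of starting points in the earlier work is replaced by a small set of times on each orbit.

To prove it we deform a box in $\n$, keeping its volume, according to the Jordan blocks of $\ad_X$. A submodularity argument shows that an excess of close returns persists under this deformation. At the same time the box can be lengthened along the flow. Its volume therefore grows until it fills the orbits of a rational normal subgroup, and we pass to the quotient. No volume is lost at any stage, and this is why the exponent is sharp.

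Several ingredients come from earlier work. Rescaled frames and close returns are the basis of \cite{FF14}. Inequalities of Brascamp--Lieb type \cite{BCCT08} and submodularity are used to prove dimension growth in homogeneous dynamics by T.~B\'enard and W.~He \cite{BH24} and by Z.~Lin \cite{Li25}. The passage from large dimension to equidistribution by an $L^2$ estimate follows the scheme of A.~Venkatesh \cite{Ve10} and of E.~Lindenstrauss, A.~Mohammadi and Z.~Wang \cite{LMW22}. The use of many small changes of scale to obtain a sharp exponent is reminiscent of \cite{BDG16}. The Diophantine part uses the slope formalism of \cite{FW94,BS21}.

\medskip
\textbf{Open problems.} Our exponent $\delta$ is not explicit, so we do not improve the known rates for one fixed smooth function. For algebraic $X$ the constants are ineffective, since they depend on the subspace theorem. We also do not bound the average width of \cite{FF14,Ki20} itself, which is sensitive to the exceptional times.

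\smallskip
\emph{Problem 1.} Find the best $\delta$ in Theorem \ref{thm:main} as a function of $\epsilon$.

\smallskip
\emph{Problem 2.} Does every orbit segment meet \emph{every} ball of radius $T^{-1/(d-1)+\epsilon}$?

\medskip
Section \ref{sec:scales} introduces scales and their deformation, and Section \ref{sec:dio} contains the Diophantine estimates. Close returns are bounded in Section \ref{sec:returns} and ergodic averages in Section \ref{sec:averages}. The results stated above are deduced in Section \ref{sec:app}.

\section{Nilflows and rescaling}\label{sec:scales}

\subsection{Background and notation}
We use the following facts from \cite[Chapter 5]{CG90}. The additive group $\Lambda'$ generated by $\log\Gamma$ is a lattice in $\n$, and it defines the rational structure. Some multiple $\Lambda=q\Lambda'$ is contained in $\log\Gamma$. Both lattices are $\Ad\Gamma$-invariant. An $\Ad\Gamma$-invariant subspace is an ideal, and the centre is rational. If $\ia$ is a rational ideal, then $M/\exp\ia$ is a compact nilmanifold. Haar measure on $N$ is Lebesgue measure $\vol$ in exponential coordinates.

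The flow $(\phi_X^t)$ is minimal if and only if $X$ lies in no proper rational subspace containing $[\n,\n]$ \cite{AGH63}. From now on we fix a countable field $K\subset\R$ and a minimal $X$ defined over $K$. We write
\[
A=\ad_X,\qquad x_t=\phi^t_X(x),
\]
so that $A^k=0$. We argue by induction on $d$, allowing $d=1$. On a one-point nilmanifold all statements are trivial.

The parameter $T$ is large. Implied constants never depend on $T$ or $x$. A quantity is \emph{negligible} if it is $O(T^{-\delta})$ for some $\delta>0$, uniformly in $x$. Convex bodies are symmetric and depend on $T$. We write $B\asymp B'$ if each body lies in a constant multiple of the other.

\subsection{Scales}
A \emph{scale} on a finite dimensional real vector space $V$ is a function $r:V\to\R\cup\{+\infty\}$, infinite only at $0$, such that every set $\{r\ge\lambda\}$ is a linear subspace. It has an \emph{adapted basis} $(e_i)$, meaning that $r(\sum y_ie_i)=\min\{r(e_i):y_i\ne0\}$. Its \emph{box} is
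\[
B_r=\Big\{\sum y_ie_i:\ |y_i|\le T^{r(e_i)}\Big\},
\]
which is independent of the adapted basis up to $\asymp$.

Every non-zero vector belongs to an adapted basis, and every subspace $W$ is spanned by part of one. The sum of the values of $r$ on that part is the \emph{degree} $\deg_rW$. Thus $\vol(B_r\cap W)\asymp T^{\deg_rW}$, and the degree takes finitely many values. The quotient $V/W$ carries the scale $\bar r(\bar Y)=\max\{r(Y):Y\in\bar Y\}$. Its box is comparable to the image of $B_r$, and its degree is $\deg_r(V/W)=\deg_rV-\deg_rW$.

If $\mathbf w$ is a Pl\"ucker vector of $W$ in the adapted basis, then
\begin{equation}\label{eq:plucker}
\deg_rW=\min\Big\{\sum_{i\in I}r(e_i):\ \mathbf w_I\ne0\Big\}.
\end{equation}
Comparing the dimensions of the intersections with each $\{r\geq\lambda\}$ gives
\begin{equation}\label{eq:degsuper}
\deg_rW+\deg_rW'\le\deg_r(W\cap W')+\deg_r(W+W').
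\end{equation}

Put $|r-r'|=\sup_{Y\ne0}|r(Y)-r'(Y)|$. Then $B_r\subset CT^{|r-r'|}B_{r'}$, and degrees are $(\dim V)$-Lipschitz for this distance. A \emph{$K$-scale} is a scale whose subspaces $\{r\ge\lambda\}$ are defined over $K$. The $K$-scales form a complete metric space. Indeed, a uniform limit $r$ of scales is a scale, and each subspace of $r$ is a subspace of any sufficiently close scale.

\begin{definition}
Let $c>0$. A $K$-scale $r$ on $\n$ is \emph{$c$-admissible} if
\begin{itemize}
\item[(A1)] $r([Y,Y'])\ge r(Y)+r(Y')+c$ for all $Y,Y'\in\n$;
\item[(A2)] $r(Y)\le r(X)$ for all $Y\notin[\n,\n]$;
\item[(A3)] $r(X)-\deg_r(\n/\ia)\le1-2c$ for every rational ideal $\ia$, including $0$ and $\n$.
\end{itemize}
It is \emph{subcritical} if $\deg_r\ia<0$ for every non-zero rational ideal $\ia$.
\end{definition}

We fix $c$ and omit it from the terminology. The admissible scales form a closed set. If $r$ is admissible and $\ia\ne\n$ is a rational ideal, then $\bar r$ is admissible on $\n/\ia$. To see this, note that minimality gives $X\notin\ia+[\n,\n]$, so (A2) yields $\bar r(\bar X)=r(X)$. The three conditions then pass directly to the quotient.

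\subsection{Rescaling}\label{ss:rescale}
Let $r$ be admissible and put
\[
\tau=r(X)+c\le1-c .
\]
By (A1), $A$ raises $r$ by at least $\tau$. It therefore induces a nilpotent operator $\bar A$, homogeneous of degree $\tau$, on $\gr\n=\bigoplus_\lambda\{r\ge\lambda\}/\{r>\lambda\}$. Choose a homogeneous Jordan basis of $\bar A$ over $K$, and lift the first vector of the $j$-th block to a vector $e_{j,0}$ defined over $K$. We obtain an adapted basis
\[
e_{j,i}=A^ie_{j,0},\qquad 0\le i\le m_j<k,\qquad r(e_{j,i})=u_j+i\tau .
\]
Write $A=A_0+A_1$, where $A_0e_{j,i}=e_{j,i+1}$ for $i<m_j$ and $A_0e_{j,m_j}=0$. Then $A_1$ raises $r$ by at least $\tau+b$, for some $b>0$.

For $s\geq0$, let $r_s$ be the scale with the same adapted basis and with
\[
r_s(e_{j,i})=u_j+i\tau+s\,(i-m_j/2).
\]
Its box has the same volume as $B_r$. Next, complete $X$ to a basis over $K$ adapted to $r_s$, and let $r_s^+$ be the scale obtained by increasing the value on $X$ by $s$. We have $|r_s-r|\le ks$ and $|r^+_s-r|\le ks$.

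\begin{lemma}\label{lem:rescale}
For all sufficiently small $s>0$, the operator $A$ raises $r_s$ by at least $\tau+s$, and $r_s(X)=r(X)$. The scales $r_s$ and $r_s^+$ satisfy {\rm(A1)} and {\rm(A2)}. If $r$ is subcritical, then $r_s^+$ is admissible.
\end{lemma}

\begin{proof}
The operator $A_0$ raises $r_s$ by at least $\tau+s$, and so does $A_1$ when $s$ is small in terms of $b$.

Put $w(e_{j,i})=i-m_j/2$. On $\gr\n$, the operators $2w$ and $\bar A$ are the semisimple element and the raising element of an $\mathfrak{sl}_2$-triple. (This is the weight filtration of \cite[\S1.6]{De80}.) The bracket induces a map $\gr\n\otimes\gr\n\to\gr\n$ of degree $c$, which commutes with $\bar A$ by the Jacobi identity. As a vector of the $\mathfrak{sl}_2$-module $\operatorname{Hom}(\gr\n\otimes\gr\n,\gr\n)$, this map is killed by the raising element, so its weights are non-negative.

Consequently, if a basis vector $e''$ occurs in the bracket of basis vectors $e$ and $e'$, then either $r(e'')>r(e)+r(e')+c$, or equality holds and $w(e'')\ge w(e)+w(e')$. In both cases (A1) persists for $r_s$ when $s$ is small.

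A basis vector outside $[\n,\n]$ is one of the $e_{j,0}$, and for such a vector $r_s\le r\le r(X)$. Hence $\{r_s>r(X)\}\subset[\n,\n]$. On the other hand $AX=0$, so the class of $X$ in $\gr\n$ is a combination of the vectors $e_{j,m_j}$, whose weights are non-negative. Hence $r_s(X)\ge r(X)$ for small $s$. This proves $r_s(X)=r(X)$, and (A2) for both $r_s$ and $r_s^+$.

It suffices to check (A1) for $r_s^+$ on its adapted basis. The only new case is
\[
r_s^+([X,Y])\ge r_s(Y)+\tau+s=r_s^+(Y)+r_s^+(X)+c .
\]

Finally, let $r$ be subcritical. Since degrees take finitely many values, $r_s^+$ is subcritical for small $s$. Condition (A3) then reduces to the case $\ia=0$. It holds there because the value on $X$ and the degree of $\n$ have both increased by $s$.
\end{proof}

\begin{lemma}\label{lem:max}
Let $\CC$ be a non-empty closed set of admissible scales. Suppose that for every subcritical $r\in\CC$ we have $r_s^+\in\CC$ for all sufficiently small $s>0$. Then $\CC$ contains a scale which is not subcritical.
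\end{lemma}

\begin{proof}
The function $r\mapsto r(X)$ is continuous and bounded above on the complete space $\CC$. By Ekeland's variational principle \cite{Ek74}, there is $r\in\CC$ such that $r'(X)-r(X)<|r'-r|/k$ for all $r'\in\CC\setminus\{r\}$. If $r$ were subcritical, then $r'=r_s^+$ would violate this inequality.
\end{proof}

\section{Diophantine estimates}\label{sec:dio}

\subsection{Schmidt fields}

\begin{definition}\label{def:field}
A field $K'\subset\R$ has \emph{property} (R) if the following holds. Let $r$ be a $K'$-scale on some $\R^m$ with $\deg_rW\le0$ for all rational subspaces $W$. Then for every $\eta>0$, the body $T^{-\eta}B_r$ contains no non-zero integer point when $T$ is large.

A \emph{Schmidt field} is a countable field $K\subset\R$ which has an extension $K'\subset\R$ of infinite degree with property (R).
\end{definition}

We quote two theorems.

\smallskip
\emph{Subspace theorem} \cite{Sc80}. Let $m\geq2$, and let $L_1,\dots,L_m$ be independent linear forms on $\R^m$ with real algebraic coefficients. For $\eta>0$, the non-zero integer solutions of $\prod|L_i(z)|<|z|^{-\eta}$ lie in finitely many proper rational subspaces.

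\smallskip
\emph{Quantitative non-divergence} \cite[Theorem 5.2 and Proposition 3.2]{KM98}. Let $U\subset\R^n$ be a ball and let $H:3^mU\to GL_m(\R)$ be a polynomial map. Let $0<\lambda\le\lambda_0\le1/m$. Assume that $\sup_U\|H\mathbf w\|\ge\lambda_0$ for all non-zero decomposable $\mathbf w\in\bigwedge^j\Z^m$, $1\le j\le m$. Then the set of $y\in U$ such that $H(y)\Z^m$ has a non-zero vector shorter than $\lambda$ has measure at most $C(\lambda/\lambda_0)^a|U|$. Here $C,a>0$ depend only on $m$, $n$ and the degree of $H$.

\smallskip
The next lemma is a form of the parametric subspace theorem \cite{FW94,BS21}. We include the short deduction.

\begin{lemma}
Every real number field is a Schmidt field. So is $\Q(\theta_1,\dots,\theta_n)$ for almost every $\theta\in\R^n$.
\end{lemma}

\begin{proof}
We first show that $\overline\Q\cap\R$ has property (R). Suppose that there are non-zero integer points $z_T\in T^{-\eta}B_r$ for an unbounded set of $T$. Take a rational subspace $W$ of minimal dimension which contains $z_T$ for an unbounded set of $T$. The coordinates $L_i$ in an algebraic adapted basis of $W$ satisfy $\prod|L_i(z_T)|\ll T^{-\eta}$, while $|z_T|\le T^C$. This is impossible if $\dim W=1$. Otherwise the subspace theorem contradicts the minimality of $W$.

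Next we show that $\Q(\theta)$ has property (R) for almost every $\theta$. We may assume that the $\theta_i$ are algebraically independent. After decreasing the values of $r$ slightly, we may assume that they are rational numbers $r_i$. The coordinates in a suitable adapted basis are the rows of a matrix $H(\theta)$ of integer polynomials. There are countably many pairs $(H,(r_i))$, so we fix one.

By \eqref{eq:plucker}, the hypothesis of (R) says the following. For each non-zero decomposable integer vector $\mathbf w$ there is $I$ such that $\sum_{i\in I}r_i\le0$ and $(H\mathbf w)_I$ is a non-zero integer polynomial. On a fixed ball, such polynomials of bounded degree have supremum $\gg1$. Quantitative non-divergence thus applies to $\operatorname{diag}(T^{-r_i})H$ with $\lambda_0\asymp1$, on small balls away from $\{\det H=0\}$. The Borel--Cantelli lemma along $T=2^l$ gives (R).

Finally, apply this in $\R^{n+1}$ and use Fubini's theorem to obtain a transcendental extension of $\Q(\theta)$ with property (R).
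\end{proof}

From now on $K$ is a Schmidt field.

\subsection{Boxes which fill a subgroup}
Let $r$ be a $K$-scale on $\n$. Let $\ia\neq0$ be a rational ideal whose degree is maximal among all rational ideals, the zero ideal included. Such an ideal exists whenever $r$ is not subcritical. Put $B_\ia=B_r\cap\ia$ and
\[
\E_\eta=\big\{\Gamma g\in M:\ \Ad_g^{-1}(\Lambda\cap\ia)+T^\eta B_\ia\ne\ia\big\}.
\]

\begin{lemma}\label{lem:fill}
For every $\eta>0$, the measure $\mu(\E_\eta)$ is negligible.
\end{lemma}

\begin{proof}
For a rational subspace $W$ put $\Delta(W)=\min_{g\in N}\deg_r(\Ad_g^{-1}W)$. The Pl\"ucker coordinates of $\Ad_g^{-1}W$, in an adapted basis over $K$, are polynomials in $\log g$ over $K$. Their degrees are less than some $D$ independent of $W$.

Let $K'$ be as in Definition \ref{def:field}. It contains an element $\theta$ which is transcendental or of degree greater than $D^d$ over $K$. Let $\log g_0$ have coordinates $\theta^{D^i}$, $0\le i<d$. None of the above polynomials vanishes at $g_0$ unless it vanishes identically. By \eqref{eq:plucker},
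\[
\Delta(W)=\deg_r(\Ad_{g_0}^{-1}W)\quad\text{for all rational }W.
\]
By \eqref{eq:degsuper}, the sum of two maximizers of $\Delta$ is a maximizer, so there is a largest one. Since $\Delta$ is $\Ad\Gamma$-invariant, the largest maximizer is an ideal. Therefore $\Delta(W)\le\deg_r\ia$ for all rational $W$.

Consider the $K'$-scale $r\circ\Ad_{g_0}^{-1}$ on $\ia$ and its dual scale on $\ia^*$, which has the dual basis and the opposite values. For rational $W\subset\ia$, the annihilator of $W$ has degree $\Delta(W)-\deg_r\ia\le0$. So property (R) applies to the dual scale.

Let $(e_i)$ be a basis of $\ia$ adapted to $r$, let $\Lambda^*\subset\ia^*$ be the lattice dual to $\Lambda\cap\ia$, and put
\[
H_T(g)\xi=\big(T^{r(e_i)}\xi(\Ad_ge_i)\big)_i .
\]
By (R), the non-zero vectors of $H_T(g_0)\Lambda^*$ have length $\gg T^{-\eta/4d}$. By Minkowski's theorem, all its sublattices have covolume $\gg T^{-\eta/4}$.

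Apply quantitative non-divergence on a ball containing $\log g_0$ and the logarithm of a fundamental domain. Outside a negligible set of $g$, the lattice $H_T(g)\Lambda^*$ has no non-zero vector shorter than $T^{-\eta/2}$. For such $g$, the transference theorem shows that $\Ad_g^{-1}(\Lambda\cap\ia)$ has covering radius $O(T^{\eta/2})$ with respect to $B_\ia$. Hence $\Gamma g\notin\E_\eta$.
\end{proof}

\section{Close return estimate}\label{sec:returns}

Let $\omega$ be the probability measure $\frac1{2T}e^{-|t|/T}dt$ on $\R$. A translation by at most $T$ changes its density by a factor at most $e$. Let $\nu$ be the image of $\omega$ under $t\mapsto x_t$, and let $\tilde\nu$ be the $\Gamma$-periodic lift of $\nu$ to $N$. For a convex body $B\subset\n$ and $y=\Gamma g$ put
\[
D_B(y)=\frac{\tilde\nu(g\exp B)}{\vol B},\qquad \ell_B(y)=\log_TD_B(y).
\]
Thus $D_B(y)$ is the ratio of the actual to the expected time spent by the orbit in the box $B$ around $y$, counted with multiplicity.

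\begin{theorem}\label{thm:returns}
If $r$ is admissible and $\eta>0$, then $\nu\{D_{B_r}>T^\eta\}$ is negligible.
\end{theorem}

\emph{Strategy.} In \S\ref{ss:basic} we prove inequalities for $\ell_B$ which hold off negligible sets. In \S\ref{ss:limit} we show that a counterexample produces a Lipschitz function $\Phi$ on scales, positive at some admissible scale. In \S\ref{ss:mono} we prove that $\Phi$ does not decrease under rescaling. In \S\ref{ss:end} we reach a scale which is not subcritical and conclude by induction.

\subsection{Basic inequalities}\label{ss:basic}
Call $B$ \emph{tame} if $[B,B]\subset T^{-c/2}B$. By the Baker--Campbell--Hausdorff formula, for fixed $a,a'>0$ and large $T$ a tame body satisfies
\[
\exp(aB)\exp(a'B)\subset\exp\big(2(a+a')B\big).
\]
If $r$ satisfies (A1), every body between $T^{-c/10}B_r$ and $T^{c/10}B_r$ is tame for large $T$. All the bodies to which we apply the next lemma are of this kind.

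\begin{lemma}\label{lem:basic}
Let $B$, $B'$ and $B+B'$ be tame. With constants depending only on $d$:
\begin{itemize}
\item[(a)] If $B\subset B'$, then $\int D_{B'}D_B^{-1}\,d\nu\ll1$.
\item[(b)] $\int D_BD_{B'}\,D_{10(B\cap B')}^{-1}D_{10(B+B')}^{-1}\,d\nu\ll1$.
\item[(c)] $\int_ED_B^{-1}\,d\nu\ll\mu(E\exp B)$ for measurable $E\subset M$.
\item[(d)] If $|t'|\le T$, then $D_{e^{t'A}B}(x_t)\asymp D_B(x_{t+t'})$.
\end{itemize}
\end{lemma}

\begin{proof}
An integral over $\Gamma\backslash N^j$ against a product of lifted measures can be computed by letting any one variable run over a fundamental domain. We use this in (a), (b) and (c).

(a) Exchanging the variables gives
\[
\int\frac{\tilde\nu(g\exp B')}{\tilde\nu(g\exp B)}\,d\nu(\Gamma g)
=\int d\nu(\Gamma h)\int_{h\exp B'}\frac{d\tilde\nu(g)}{\tilde\nu(g\exp B)} .
\]
A maximal packing by translates of $\exp(B/16)$ shows that $h\exp B'$ is covered by $O(\vol B'/\vol B)$ sets $g_i\exp(B/4)$. If $g$ lies in one of these sets, then $g\exp B$ contains it. So each set contributes at most $1$ to the inner integral.

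(b) We have $\vol(B+B')\vol(B\cap B')\asymp\vol B\vol B'$, as one sees by diagonalizing the two John ellipsoids simultaneously. So it suffices to bound the integral of
\[
\tilde\nu\big(g\exp10(B\cap B')\big)^{-1}\,\tilde\nu\big(g\exp10(B+B')\big)^{-1}
\]
over triples $(g,h,h')$ modulo $\Gamma$ with $h\in g\exp B$ and $h'\in g\exp B'$. Put $G_h=h\exp4(B+B')$. Then $h'\in G_h$, and the second factor is at most $\tilde\nu(G_h)^{-1}$. For fixed $h$ and $h'$, the variable $g$ runs over $h\exp B\cap h'\exp B'$. This set lies in $g\exp4(B\cap B')$ for each of its points $g$, so the first factor has integral at most $1$ in $g$. Integrating next in $h'\in G_h$ and then in $h$ gives at most $1$.

(c) Write $\vol(B/4)$ as the integral of $1$ over $h\in g\exp(B/4)$ and exchange the variables. For fixed $h$, the variable $g$ runs over a subset of $h\exp(B/4)$, and $h\exp(B/4)\subset g\exp B$. So the integral in $g$ is at most $1$. It vanishes unless $\Gamma h\in E\exp B$.

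(d) We have $\exp(e^{t'A}B)=\exp(t'X)\exp(B)\exp(-t'X)$ and $\det e^{t'A}=1$. Right translation by $\exp(t'X)$ changes $\tilde\nu$ by a bounded factor.
\end{proof}

We record three consequences. Let $\delta>0$ be small. If $B\subset T^\delta B'$ and $B'\subset T^\delta B$, then outside a set of $\nu$-measure $O(T^{-\delta})$,
\begin{equation}\label{eq:compare}
|\ell_B-\ell_{B'}|=O(\delta).
\end{equation}
Indeed, both bodies lie in $B''=T^\delta B'$, with volume ratio at most $T^{2d\delta}$. This gives $\ell_B,\ell_{B'}\le\ell_{B''}+2d\delta$, and (a) with Markov's inequality gives the opposite bounds.

Similarly (b) and \eqref{eq:compare} give, outside a set of $\nu$-measure $O(T^{-\delta})$,
\begin{equation}\label{eq:super}
\ell_B+\ell_{B'}\le\ell_{B\cap B'}+\ell_{B+B'}+O(\delta).
\end{equation}

Finally, (c) gives $\nu(E)\le\nu\{D_{B_r}>T^\eta\}+O(T^\eta\mu(E\exp B_r))$ for every $\eta>0$. So if Theorem \ref{thm:returns} holds for $r$, then
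\begin{equation}\label{eq:thick}
\mu(E\exp B_r)\ \text{negligible}\quad\Longrightarrow\quad\nu(E)\ \text{negligible}.
\end{equation}

\begin{lemma}\label{lem:rare}
Assume Theorem \ref{thm:returns} in dimensions less than $d$. Let $r$ be admissible, and let $\ia$ and $\E_\eta$ be as in Lemma \ref{lem:fill}. Then $\nu(\E_\eta)$ is negligible for every $\eta>0$.
\end{lemma}

\begin{proof}
For $Y\in B_r$, the map $\Ad_{\exp Y}$ sends $B_\ia$ into $2B_\ia$ by (A1). Hence $\E_\eta\exp B_r\subset\E_{\eta/2}$. These sets are invariant under the centre of $N$. Apply Lemma \ref{lem:fill}, and then \eqref{eq:thick} on the quotient of $M$ by the centre, with the quotient scale.
\end{proof}

\subsection{The limit function}\label{ss:limit}
Suppose that Theorem \ref{thm:returns} holds in smaller dimensions and fails for $r_0$ and $\eta_0$. Then there are a sequence $T\to\infty$, points $x=x(T)$ and sets of times $E=E(T)$ with
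\begin{equation}\label{eq:large}
\omega(E)\ge T^{-o(1)},
\end{equation}
such that $\ell_{B_{r_0}}(x_t)>\eta_0$ for $t\in E$. Note that no negligible set can contain $E$.

Let $\mathcal R$ be the set of $K$-scales at distance less than $c/20$ from a scale satisfying (A1). For $r\in\mathcal R$, the function $\ell_{B_r}$ is bounded above, because $g\exp B_r$ contains at most $T^C$ points of any $\Gamma$-orbit. It is at least $-1$ outside a negligible set, by Lemma \ref{lem:basic}(c).

The members of $\mathcal R$ with rational values form a countable dense set. By the pigeonhole principle and a diagonal argument, we can pass to a subsequence and shrink $E$, keeping \eqref{eq:large}, so that for each of them $\ell_{B_r}(x_t)$ converges uniformly on $E$ to a number $\Phi(r)$.

By \eqref{eq:compare}, $\Phi$ extends to a locally Lipschitz function on $\mathcal R$. Moreover, for every $r\in\mathcal R$ and $\delta>0$,
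\begin{equation}\label{eq:limit}
|\ell_{B_r}(x_t)-\Phi(r)|\le\delta\quad\text{for all $t\in E$ outside a negligible set}.
\end{equation}
In particular $\Phi(r_0)\ge\eta_0$. We also write $\Phi(B)$ for $\Phi(r)$ when $B\asymp B_r$. For boxes with a common adapted basis, \eqref{eq:super} gives
\begin{equation}\label{eq:Phisuper}
\Phi(B)+\Phi(B')\le\Phi(B\cap B')+\Phi(B+B').
\end{equation}

\subsection{Monotonicity}\label{ss:mono}
Fix an admissible $r$, with the notation of \S\ref{ss:rescale}. For $(v,\sigma)$ near $(u,\tau)$, let $B(v,\sigma)$ be the box with sides $T^{v_j+i\sigma}e_{j,i}$. We take the neighbourhood so small that $\sigma<1$ and
\begin{equation}\label{eq:A1small}
T^\sigma A_1B(v,\sigma)\subset T^{-b/2}B(v,\sigma).
\end{equation}

Fix a block $j$. Let $\iv$ be its span and $m=m_j+1$ its dimension. Let $U=B(v,\sigma)$, and let $U'$ be obtained from $U$ by decreasing $v_j$ by a small $\epsilon\in(0,b/4)$. For a subspace $W\subset\iv$ put
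\[
U_W=U'+(U\cap W).
\]

\begin{lemma}\label{lem:BL}
If $1\le h\le m$ and $V=\Span(e_{j,0},\dots,e_{j,h-1})$, then
\[
\Phi(U_V)\le\frac hm\,\Phi(U)+\Big(1-\frac hm\Big)\Phi(U').
\]
\end{lemma}

\begin{proof}
For $|z|\le1$ put $V(z)=e^{zT^\sigma A_0}V$. The map $T^\sigma A_0$ sends each of $U$ and $U'$ into itself. By \eqref{eq:A1small}, the map $e^{zT^\sigma A}-e^{zT^\sigma A_0}$ sends $U$ into $U'$. Hence
\begin{equation}\label{eq:shiftbox}
e^{zT^\sigma A}U_V\asymp U_{V(z)} .
\end{equation}

Use coordinates on $\iv$ in which $U\cap\iv$ is the unit cube. Then $V(z)$ is spanned by $p(z),p'(z),\dots,p^{(h-1)}(z)$, where $p(z)=(z^i/i!)_{0\le i<m}$.

Let $Q\subset\iv$ be any subspace. Independent linear forms vanishing on $Q$ give independent polynomials when composed with $p$, and the Wronskian of independent polynomials is non-zero. So the projection $V(z)\to\iv/Q$ has maximal rank for all but finitely many $z$. The sum of the squares of its maximal minors, computed with an orthonormal basis of the annihilator of $Q$, is a polynomial of bounded degree. Its norm is bounded below, by compactness of the Grassmannian.

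Fix a small $\delta>0$. It follows that, outside a set of $z$ which is negligible uniformly in $Q$, all singular values of the projection are at least $T^{-\delta}$. We call such $z$ \emph{transverse} to $Q$. For transverse $z$, the bodies $U_Q+U_{V(z)}$ and $U_Q\cap U_{V(z)}$ agree with $U_{Q+V(z)}$ and $U_{Q\cap V(z)}$ respectively, up to a factor $O(T^\delta)$.

Given $z_1,\dots,z_m\in[-1,1]$, put $Q_0=0$ and
\[
Q_i=\begin{cases}Q_{i-1}+V(z_i)&\text{if }\dim Q_{i-1}+h\le m,\\ Q_{i-1}\cap V(z_i)&\text{otherwise.}\end{cases}
\]
Suppose that each $z_i$ is transverse to $Q_{i-1}$. In the first case $Q_{i-1}\cap V(z_i)=0$, and in the second case $Q_{i-1}+V(z_i)=\iv$. Hence $\dim Q_i\equiv ih\pmod m$, and $Q_m$ is $0$ or $\iv$.

Consider the tuples $(t,z_1,\dots,z_m)$ for which $t$ and all the times $t+z_iT^\sigma$ lie in $E$. Cut $\R$ into intervals of length $T^\sigma$ and apply Jensen's inequality to the density of $E$ in these intervals. This shows that these tuples have measure $\gg\omega(E)^{m+1}\ge T^{-o(1)}$ for $\omega\times dz$.

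By Fubini's theorem, the tuples for which transversality fails, or for which one of finitely many instances of \eqref{eq:compare}, \eqref{eq:super} or \eqref{eq:limit} fails, form a negligible set. We can therefore choose a tuple outside it. Put $\psi(W)=\ell_{U_W}(x_t)$. By \eqref{eq:shiftbox} and Lemma \ref{lem:basic}(d), we may assume that, up to errors $O(\delta)$,
\[
\psi(0)=\Phi(U'),\qquad\psi(\iv)=\Phi(U),\qquad\psi(V(z_i))=\Phi(U_V),
\]
\[
\psi(Q_{i-1})+\psi(V(z_i))\le\psi(Q_{i-1}\cap V(z_i))+\psi(Q_{i-1}+V(z_i)).
\]

The function
\[
\psi_0(W)=\psi(W)-\psi(0)-\frac{\dim W}m\big(\psi(\iv)-\psi(0)\big)
\]
satisfies the same inequality and vanishes at $0$ and $\iv$. Hence
\[
\psi_0(Q_{i-1})+\psi_0(V(z_i))\le\psi_0(Q_i)+O(\delta).
\]
Summing over $i$ gives $\sum_i\psi_0(V(z_i))\le O(\delta)$. Letting $\delta\to0$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:mono}
For all sufficiently small $s>0$, we have $\Phi(r)\le\Phi(r_s)\le\Phi(r_s^+)$.
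\end{proposition}

\begin{proof}
Put $F(v,\sigma)=\Phi(B(v,\sigma))$. Fix $(v,\sigma)$ near $(u,\tau)$ and a small $\epsilon>0$, and let $B=B(v,\sigma)$. For an integer vector $a=(a_j)$ let $U(a)=B(v-\epsilon a,\sigma+\epsilon)$. The box $B$ is obtained from $U(0)$ by multiplying the side $(j,i)$ by $T^{-i\epsilon}$. In particular $U(k,\dots,k)\subset B\subset U(0)$.

We move $a$ from $0$ to $(k,\dots,k)$ in $k$ rounds. In round $h$ we raise the coordinates of $a$ from $h-1$ to $h$, one at a time. Consider the step $U\supset U'$ of round $h$ which changes $a_j$. Comparing sides gives
\[
(B+U')\cap U\asymp U_V,\qquad V=\Span(e_{j,i}:i<h).
\]
Apply \eqref{eq:Phisuper} to $B+U'$ and $U$, and then Lemma \ref{lem:BL}. We obtain
\[
\Phi(B+U')-\Phi(B+U)\le\Phi(U_V)-\Phi(U)\le\Big(1-\frac h{m_j+1}\Big)_+\big(\Phi(U')-\Phi(U)\big).
\]
The left sides telescope, and so
\begin{equation}\label{eq:difference}
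F(v,\sigma)-F(v,\sigma+\epsilon)\le\sum_{\text{steps}}\Big(1-\frac h{m_j+1}\Big)_+\big(\Phi(U')-\Phi(U)\big).
\end{equation}

This is a linear inequality, with constant coefficients, between translates of $F$. It is therefore inherited by every mollification $F^*$ of $F$, on a smaller neighbourhood. Divide by $\epsilon$ and let $\epsilon\to0$. Since $\sum_{h\ge1}(1-h/(m_j+1))_+=m_j/2$, we get
\[
\partial_\sigma F^*-\sum_j\frac{m_j}2\,\partial_{v_j}F^*\ge0 .
\]
Thus $F^*$ is non-decreasing along the line $s\mapsto((u_j-sm_j/2)_j,\tau+s)$. By continuity so is $F$. This proves $\Phi(r)\le\Phi(r_s)$.

For the second inequality, construct $B_{r_s}$ from the adapted basis containing $X$. The sets
\[
g\exp(B_{r_s})\exp(5nT^{r(X)}X),\qquad n\in\Z,\quad|n|\le T^s,
\]
are disjoint and lie in $g\exp(12B_{r_s^+})$. They have comparable $\tilde\nu$-measures, because $5T^{r(X)+s}\le T$. Since $\vol B_{r_s^+}=T^s\vol B_{r_s}$, we get $D_{B_{r_s}}\ll D_{12B_{r_s^+}}$ everywhere. Now use \eqref{eq:compare} and \eqref{eq:limit}.
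\end{proof}

\subsection{Proof of Theorem \ref{thm:returns}}\label{ss:end}
The set $\CC$ of admissible scales with $\Phi\ge\eta_0$ is closed and contains $r_0$. By Lemma \ref{lem:rescale}, Proposition \ref{prop:mono} and Lemma \ref{lem:max}, it contains a scale $r$ which is not subcritical. Let $\ia\neq0$ be a rational ideal of maximal degree, and use bars for objects on $M/\exp\ia$.

Fix $\eta>0$ and let $y=\Gamma g\notin\E_\eta$. Then $T^\eta B_\ia$ contains a fundamental domain of the lattice $\Ad_g^{-1}(\Lambda\cap\ia)$. Consequently
\[
\#\big(\Ad_g^{-1}(\Lambda'\cap\ia)\cap4B_\ia\big)\ll T^{d\eta}\vol B_\ia .
\]
Suppose that two points of $g\exp B_r$ differ by left multiplication by $\gamma\in\Gamma\cap\exp\ia$. Then $\Ad_g^{-1}\log\gamma\in4B_\ia$. So the last bound controls the number of points of a $\Gamma$-orbit in $g\exp B_r$ with a given image in $N/\exp\ia$. Since $\vol B_r\asymp\vol B_\ia\cdot\vol\bar B_r$, we conclude that
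\[
D_{B_r}(y)\ll T^{d\eta}\,\bar D_{\bar B_r}(\bar y).
\]
By Lemma \ref{lem:rare} and the induction hypothesis, $\ell_{B_r}\le(d+2)\eta$ outside a set of negligible $\nu$-measure. Hence $\Phi(r)\le(d+2)\eta$, which is a contradiction when $\eta$ is small.
\qed

\section{Bounds on ergodic averages}\label{sec:averages}

Call $f\in C^1(M)$ \emph{$B$-smooth} if $|f|\le1$ and $|Yf|\le1$ for all $Y\in B$. Put
\[
\Disc(B)=\sup\left|\frac1T\int_0^Tf(x_t)\,dt-\int_Mf\,d\mu\right|,
\]
where the supremum is over $x\in M$ and $B$-smooth $f$. Enlarging $B$ decreases $\Disc(B)$. Replacing $B$ by a comparable body changes it by a bounded factor.

\begin{theorem}\label{thm:disc}
If $r$ is admissible and $\beta>0$, then $\Disc(T^\beta B_r)$ is negligible.
\end{theorem}

It suffices to treat $\beta$ small in terms of $c$ and $d$. Fix such a $\beta$. Call an admissible scale $r$ \emph{good} if $\Disc(T^{\beta'}B_r)$ is negligible for some $\beta'<\beta$. This is an open condition on $r$. By Lemma \ref{lem:max}, applied to the admissible scales which are not good, Theorem \ref{thm:disc} follows by induction on $d$ from the next two lemmas.

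\begin{lemma}
Assume Theorem \ref{thm:disc} in dimensions less than $d$. Then every admissible scale which is not subcritical is good.
\end{lemma}

\begin{proof}
Let $\ia\neq0$ be a rational ideal of maximal degree, and put $\Omega=T^{\beta/4}B_\ia$. We claim that
\[
y\exp\ia=y\exp(2\Omega)\quad\text{for }y=\Gamma g\notin\E_{\beta/4}.
\]
By (A1), $[\Omega,\Omega]\subset T^{-c/2}\Omega$. If $Y\in2\Omega$ and $Y'\in\Omega$, then $W=\log(e^Ye^{Y'})$ lies in $4\Omega$. Choose $Z\in\Ad_g^{-1}(\Lambda\cap\ia)$ with $W-Z\in\Omega$. Then $ye^W=ye^{-Z}e^W$ and $\log(e^{-Z}e^W)\in2\Omega$. So $y\exp(2\Omega)$ is invariant under $\exp\Omega$, which generates $\exp\ia$. This proves the claim.

Let $f$ be $T^{\beta/2}B_r$-smooth, and let $\bar f$ be its average along the fibres of $M\to M/\exp\ia$. By the claim, $f=\bar f+O(T^{-\beta/4})$ outside $\E_{\beta/4}$. The orbit spends a negligible proportion of $[0,T]$ in that set, by Lemma \ref{lem:rare}.

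Right translations permute the fibres and preserve their invariant measures. So $\bar f$ is $T^{\beta/2}\bar B_r$-smooth on the quotient, and the induction hypothesis applies to it. Hence $\Disc(T^{\beta/2}B_r)$ is negligible.
\end{proof}

\begin{lemma}
Let $r$ be admissible and subcritical, and let $s>0$ be sufficiently small in terms of $r$ and $\beta$. If $r_s^+$ is good, then $r$ is good.
\end{lemma}

\begin{proof}
Assume that Lemma \ref{lem:rescale} applies and that $ks<\beta/8$. Write
\[
B=B_r,\qquad B'=B_{r_s},\qquad L=T^{\tau+s}\le T^{1-c/2}.
\]
Choose $\beta/2<\beta_1<\beta_2<\beta_3<\beta$ such that $\Disc(T^{\beta_1}B_{r_s^+})$ is negligible. For $|t|\le L$, the map $e^{tA}$ sends $B'$ into $CB'$ and $B$ into $CT^{ks}B$.

\smallskip
\emph{Step 1: $\Disc(T^{\beta_1}B')$ is negligible.} Average a $T^{\beta_1}B'$-smooth function along the flow, over the time $T^{r(X)+s+\beta_1}\le L$. The result is a bounded multiple of a $T^{\beta_1}B_{r_s^+}$-smooth function. Its space average is unchanged, and its time average changes by $O(L/T)$.

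\smallskip
\emph{Step 2: smoothing operators.} For $\kappa\in L^1(\n)$ put
\[
R(\kappa)f(y)=\int_\n f(y\exp Y)\,\kappa(Y)\,dY .
\]
Fix a real even Schwartz function on $\R^d$ whose Fourier transform is compactly supported and equal to $1$ near $0$. Let $\kappa$ and $\kappa'$ be its push-forwards, as densities, under the linear maps which take the unit cube to $T^{\beta_2}B$ and to $T^{\beta_1}B'$. Put $\chi=\kappa-\kappa*\kappa'$, where $*$ is additive convolution. Let $\chi_t$ be the push-forward of $\chi$ under $e^{tA}$, for $0\le t\le L$.

Let $\kappa_1$ and $\kappa_2$ be convolutions of at most $2k$ of the kernels $\kappa$, $\kappa'$, $\chi_t$. We claim that
\begin{equation}\label{eq:conv}
\|R(\kappa_1)R(\kappa_2)-R(\kappa_1*\kappa_2)\|\ \text{is negligible on $L^2$ and on $L^\infty$}.
\end{equation}
To see this, use coordinates in which $B$ is the unit cube. The kernels have $L^1$ norm $O(1)$. They and their gradients are $O(T^{C\beta})$, and they decay rapidly beyond $|Y|=T^{C\beta}$, where $C$ depends only on $d$. By (A1), the group law in these coordinates is
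\[
Y+Y'+O\big(T^{-c}(1+|Y|+|Y'|)^k\big).
\]
So group convolution and additive convolution differ by $O(T^{-c+C'\beta})$ in $L^1$, where $C'$ depends only on $d$. This proves \eqref{eq:conv}, since $\beta$ is small.

Now let $f$ be $T^{\beta_3}B$-smooth. The function $R(\kappa')f$ has the same mean as $f$, and it is a bounded multiple of a $T^{\beta_1}B'$-smooth function. The latter follows by moving the derivative onto $\kappa'$ and using (A1) for $r_s$. By Step 1, it remains to show that the time average of $f-R(\kappa')f$ is negligible. Up to $O(L/T)$, this equals the time average of
\[
G=\frac1L\int_0^L\big(f-R(\kappa')f\big)\circ\phi^t_X\,dt .
\]
Since $\beta_1-2ks>\beta/4$, the function $G$ is a bounded multiple of a $T^{\beta/4}B$-smooth function.

We have $R(\kappa)f=f+O(T^{\beta_2-\beta_3})$. So \eqref{eq:conv} gives $f-R(\kappa')f=R(\chi)f$, up to a negligible uniform error. Up to such an error, therefore,
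\begin{equation}\label{eq:G}
G=\frac1L\int_0^LR(\chi_t)(f\circ\phi_X^t)\,dt .
\end{equation}

\smallskip
\emph{Step 3: $\|G\|_2$ is negligible.} Fix $\delta>0$ with $k\delta<\beta_2-\beta_1$. We claim that $\chi_{t_1}*\dots*\chi_{t_k}=0$ whenever $t_1,\dots,t_k\in[0,L]$ are $LT^{-\delta}$-separated.

Otherwise there is $\xi\in\n^*$ with $\hat\chi(\xi\circ e^{t_iA})\ne0$ for all $i$. For $Y\in B$, the polynomial $t\mapsto\xi(e^{tA}Y)$ has degree less than $k$. It is $O(T^{-\beta_2})$ at each $t_i$, by the support of $\hat\kappa$. Lagrange interpolation gives
\[
\big|\xi\big(e^{t_1A}(LA)^iY\big)\big|\ll T^{k\delta-\beta_2}\qquad(Y\in B,\ i\ge0).
\]
The side $(j,i)$ of $B'$ equals $T^{-sm_j/2}(LA)^i(T^{u_j}e_{j,0})$. Hence $\xi\circ e^{t_1A}$ is $o(T^{-\beta_1})$ on $B'$. But then $\hat\kappa'(\xi\circ e^{t_1A})=1$, so $\hat\chi$ vanishes at this point. This contradiction proves the claim.

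Each $R(\chi_t)$ is self-adjoint on $L^2(M)$, since $\chi_t$ is real and even. Put $P=\frac1L\int_0^LR(\chi_t)^2dt$, and expand $P^k$ as an average over $(t_1,\dots,t_k)$. The separated tuples contribute negligible operators, by the claim and \eqref{eq:conv}. The other tuples have proportion $O(T^{-\delta})$ and contribute bounded operators. So $\|P\|=\|P^k\|^{1/k}$ is negligible.

For a unit vector $\varphi\in L^2(M)$, the pairing of $\varphi$ with the right side of \eqref{eq:G} is at most
\[
\frac1L\int_0^L\|R(\chi_t)\varphi\|_2\,dt\le\|P\|^{1/2}.
\]
Thus $\|G\|_2\ll T^{-\delta_1}$ for some $\delta_1>0$, uniformly in $f$.

\smallskip
\emph{Step 4: conclusion.} Let $0<\delta_2<\min(\delta_1,\beta/4)$ and $E=\{|G|>T^{-\delta_2}\}$. By the smoothness of $G$, we have $E\exp B\subset\{|G|>T^{-\delta_2}/2\}$. This set has Haar measure $O(T^{2\delta_2-2\delta_1})$. By Theorem \ref{thm:returns} and \eqref{eq:thick}, $\nu(E)$ is negligible. Hence the time average of $|G|$ over $[0,T]$ is negligible, and so is $\Disc(T^{\beta_3}B)$.
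\end{proof}

This completes the proof of Theorem \ref{thm:disc}.

\section{Proof of the main results and applications}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:frames}]
Choose $c>0$ with $\sum\rho_i+(d+1)c\le1$. Let $r$ be the scale with adapted basis $(X,Y_1,\dots,Y_{d-1})$ and values
\[
r(X)=-c,\qquad r(Y_i)=-c-\rho_i .
\]
Every bracket with $Y_i$ lies in $\Span(Y_i,\dots,Y_{d-1})$, where $r\ge r(Y_i)$. Since $r\le-c$ on non-zero vectors, (A1) and (A2) follow. For every rational ideal $\ia$,
\[
r(X)-\deg_r(\n/\ia)\le-c+\sum\rho_i+dc\le1-2c .
\]
So $r$ is admissible. The box $T^cB_r$ has sides $X$ and $T^{-\rho_i}Y_i$.

Let $\|f\|_\infty+\sum T^{-\rho_i}\|Y_if\|_\infty\le1$. Replace $f$ by $\int_0^1f\circ\phi^t_X\,dt$. This changes the time average by $O(1/T)$. The new function has bounded derivative along $X$. Its derivatives along $T^{-\rho_i}Y_i$ remain bounded, because the spans above are ideals and the $\rho_i$ are non-increasing. Theorem \ref{thm:disc} with $\beta=c$ now gives the result.
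\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a rational hyperplane containing $[\n,\n]$. By minimality it does not contain $X$. Choose a rational basis $(Y_i)$ of it which passes through the descending central series. We may assume that $\epsilon<1/(d-1)$. Apply Theorem \ref{thm:frames} with $\rho_i=1/(d-1)-\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
Let $\lambda=T^{-1/(d-1)+\epsilon}$. There is a $C^1$ function $0\le f\le1$ with $\|\nabla f\|_\infty\ll1/\lambda$, which vanishes on the segment $\{x_t:0\le t\le T\}$ and equals $1$ outside its $\lambda$-neighbourhood. By Theorem \ref{thm:main},
\[
\mu\{y:\tau_\lambda(x,y)>T\}\ll T^{-\delta}.
\]
On the other hand, for $\lambda=T^{-1/(d-1)-\epsilon}$ the volume bound gives
\[
\mu\{y:\tau_\lambda(x,y)\le T\}\ll T^{-\epsilon}.
\]
Apply the Borel--Cantelli lemma along $T=2^l$, use the monotonicity of $\tau_\lambda$ in $\lambda$, and let $\epsilon\to0$.
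\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $J$ be the unipotent integer matrix defined by $(Jy)_j=\sum_{i=1}^j\binom jiy_i$, and let $\mathbf a=(\alpha,\dots,\alpha)$. The points $(\alpha n,\dots,\alpha n^k)$ form the orbit of $0$ under the map $y\mapsto Jy+\mathbf a$ of $\T^k$.

Let $N=\R^k\rtimes\R$, with product $(v,t)(v',t')=(v+J^{-t}v',t+t')$, and let $\Gamma=\Z^k\rtimes\Z$. Put $X=\log(J^{-1}\mathbf a,1)$. Then $X$ is defined over $\Q(\alpha)$. It projects to $(\alpha,1)$ in the Abelianization, so its flow is minimal. Its time one map on the fibre $\{t=0\}\simeq\T^k$ is $y\mapsto Jy+\mathbf a$.

Fix $\zeta\in C_c^\infty(0,1)$ with integral $1$. Define a function on $M$ by $\phi^t_X(y)\mapsto f(y)\zeta(t)$, for $y\in\T^k$ and $0\le t<1$. Theorem \ref{thm:main}, with $d=k+1$, applied to this function gives the inequality. For the last assertion, take for $f$ a sum of bump functions, one in each cube that is not visited.
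\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blocks}]
Use the basis from the proof of Theorem \ref{thm:main}. Let $l_i$ be the depth of $Y_i$ in the descending central series, so that $\sum_i(k-l_i)=S$. Since $\|e^{-tA}Y_i\|\ll(1+|t|)^{k-l_i}$, we have
\[
\|Y_i(\Psi\circ I_H)\|_\infty\ll H^{k-l_i+1/2}.
\]
Apply Theorem \ref{thm:frames} with $\rho_i=\eta(k-l_i+1/2)$. These exponents have sum $\eta\,(S+(d-1)/2)<1$.
\end{proof}

\end{document}
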